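# An Inverse Problem with Local Data and $W^{1,p}$ Conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Calderón's problem on a smooth compact Riemannian manifold of dimension $n\ge3$, with all measurements confined to an arbitrary open part of the boundary. We prove that the Kakeya maximal estimate with exponent $p_0$ implies uniqueness of $W^{1,p}$ conductivities and $W^{-1,p}$ potentials for $p>2n-p_0$. Classical Kakeya bounds give $p>(10n-3)/7$. The full maximal conjecture, a proof of which has been announced, gives every $p>n$. The main tool is a Carleman estimate in two variables whose direction is selected after the solution is known.

**Keywords:** Calderón problem, local data, rough conductivities, Green's function, Carleman estimates, Kakeya maximal function

## 1 Introduction

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold with boundary, of dimension $n\ge3$. Let $\Gamma\subset\partial M$ be open and nonempty, and let $\gamma\in W^{1,p}(M)$, $p>n$, be strictly positive.

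For $f$ supported in $\Gamma$, the forward problem is to find $v\in H^1(M)$ with
$$\operatorname{div}(\gamma\nabla v)=0\ \text{ in } M,\qquad v|_{\partial M}=f.$$
The inverse problem, which goes back to [Ca], asks whether the map $\Lambda^\Gamma_\gamma\colon f\mapsto\gamma\partial_\nu v|_\Gamma$ determines $\gamma$.

For Euclidean domains and $\Gamma=\partial M$, uniqueness was proved for smooth conductivities in [SU], for $C^1$ conductivities in [HT], for Lipschitz conductivities in [CR], and in $W^{1,n}$ for $n=3,4$ in [Ha]. The recent preprint [CJLT] treats $W^{1,2}$ conductivities.

The case of an arbitrary $\Gamma$ was open even for smooth coefficients until [OA]. That paper joins the two Green's functions into a mixed kernel and continues it towards the diagonal. The method was simplified in [CFKU], which recovers bounded potentials and hence $C^{1,1}$ conductivities. A different Euclidean proof is given in [FK], and Hölder conductivities are studied in [Hol].

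Our goal is to allow unbounded gradients, with $p$ approaching the scale-invariant value $n$. The obstacle is that the usual Carleman estimates cannot absorb an $L^p$ drift when $p<(3n-2)/2$, see [BKRS]. With full data one can avoid unfavourable weights by choosing the direction of a special solution. Here the direction is dictated by the unknown mixed kernel.

### 1.1 Statement of Results

For a function $f$ on $\mathbb R^n$, let $f^*_\delta(\theta)$ be the largest average of $|f|$ over tubes of length $1$, radius $\delta$ and direction $\theta$. Fix $p_0\in[2,n]$ such that
$$\|f_\delta^*\|_{L^{p_0}(\mathbb S^{n-1})}\le C_\varepsilon\,\delta^{1-n/p_0-\varepsilon}\|f\|_{L^{p_0}(\mathbb R^n)}\quad\text{for all }\varepsilon>0,\ 0<\delta<1. \tag{K}$$
**Throughout, $2n-p_0<p<\infty$.**

A *potential* is an expression $q=q^0-\operatorname{div}F$ with complex $q^0\in L^{p/2}$ and $F\in L^p$. The operator $L=-\Delta+q$ is defined by the symmetric bilinear form
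$$\mathfrak a_q(v,h)=\int_M\nabla v\cdot\nabla h+F\cdot\nabla(vh)+q^0vh.$$
Let $H^1_\Gamma$ be the closure in $H^1(M)$ of the smooth functions whose support meets $\partial M$ only in $\Gamma$. The local Cauchy data set is
$$C_q^\Gamma=\big\{\big(v|_{\partial M},\ \mathfrak a_q(v,\cdot)|_{H^1_\Gamma}\big):\ v\in H^1_\Gamma,\ Lv=0\text{ in }M^\circ\big\}.$$

**Theorem 1.1.** *If $C^\Gamma_{q_1}=C^\Gamma_{q_2}$, then $\mathfrak a_{q_1}=\mathfrak a_{q_2}$ on $H^1_\Gamma\times H^1_\Gamma$. In particular, $q_1=q_2$ in $M^\circ$.*

**Corollary 1.2.** *If $\gamma_1,\gamma_2\in W^{1,p}(M)$ are strictly positive and $\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$, then $\gamma_1=\gamma_2$.*

The available cases of (K) give the following ranges.

| Source of (K) | $p_0$ | Uniqueness for |
|---|---|---|
| Wolff [W2] | $(n+2)/2$ | $p>(3n-2)/2$ |
| Katz–Tao [KT] | $(4n+3)/7$ | $p>(10n-3)/7$ |
| Kakeya maximal conjecture | $n$ | $p>n$ |

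The first two rows are unconditional. For $n=3$ the maximal conjecture is the main theorem of the preprint [OK]. In general it follows from the local smoothing conjecture (see [Ta]), and a proof of the latter in all dimensions has been announced by OpenAI, as reported in [Ku]. We have not checked these manuscripts, and only the last row depends on them. We do not reach the endpoint $p=n$.

Theorem 1.1 follows from a local statement.

**Proposition 1.3.** *Let $\Omega$ be an open subset of a closed Riemannian manifold, and let $L_j=-\Delta+q_j\colon H^1_0(\Omega)\to H^{-1}(\Omega)$ be invertible, with Green's functions $G_j$. Suppose that $q_1=q_2$ in an open set $U$ and $G_1=G_2$ on $U\times U$. If $x_*\in\Omega$ lies on the boundary of a small geodesic ball contained in $U$, then $q_1=q_2$ near $x_*$.*

In this situation the *mixed kernel* $K(x,y)$ is defined as $G_1(x,y)$ for $y\in U$ and as $G_2(x,y)$ for $x\in U$. Off the diagonal it satisfies $L_{1,x}K=L_{2,y}K=0$.

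**Theorem 1.4.** *There is a ball $B_1$ about $x_*$ such that $K$ extends to a solution of both equations on $(B_1\times B_1)\setminus\mathrm{diag}$. For every $\varepsilon>0$,*
$$|K(x,y)|\le C_\varepsilon\exp\big(d_g(x,y)^{-\varepsilon}\big).$$

The mixed kernel and its continuation come from [OA]. The integration by parts on a negatively curved product is that of [CFKU]. Averaging over directions was introduced in this subject in [HT], and Kakeya estimates were used for full data in [PV]. Tilting a Carleman weight to suit a given solution is an idea of Wolff [W1].

Section 2 fixes the geometry. Section 3 proves the Carleman estimates and is the only place where (K) is applied. Section 4 proves Theorem 1.4. Section 5 improves its bound, using that the drift is a gradient, and proves Proposition 1.3. Section 6 proves Theorem 1.1 and Corollary 1.2.

## 2 Setup

Until the end of Section 5 we assume the hypotheses of Proposition 1.3 and work in a small geodesic ball $B$ about $x_*$. Put $\Sigma=B\setminus U$.

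### 2.1 Change of Metric and of Unknown

A smooth conformal change of $g$ preserves our class of potentials and multiplies both Green's functions by the same smooth factors. We may therefore assume that there is a smooth function $\rho$ on $B$ with
$$\rho(x_*)=0,\qquad d\rho\ne0,\qquad\operatorname{Hess}\rho>0,\qquad\Sigma\subset\{\rho\le-c\,d_g(x_*,\cdot)^2\}.$$
Indeed, take a defining function of the ball in $U$, positive inside, and subtract $d_g(x_*,\cdot)^2$ to obtain $\rho_1$. Replacing $g$ by $e^{2C\rho_1}g$ near $x_*$ makes $\operatorname{Hess}\rho_1$ positive on $\ker d\rho_1$. Then $\rho=\rho_1+C'\rho_1^2$ has the stated properties once $B$ is small.

On a small ball, a Neumann series in $W^{1,p}_0$ gives a solution of $L_jv=0$ uniformly close to $1$. Write it as $e^{\varphi_j}$, with $\varphi_j\in W^{1,p}$. Then
$$L_j(e^{\varphi_j}h)=-e^{\varphi_j}\mathcal L_jh,\qquad\mathcal L_j=\Delta+b_j\cdot\nabla,\qquad b_j=2\nabla\varphi_j\in L^p.$$
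On a product, $\mathcal L_1$ acts in $x$ and $\mathcal L_2$ in $y$. A *joint solution* is a function, locally in $H^2\otimes H^2$, that both operators annihilate. The kernel
$$k=e^{-\varphi_1(x)-\varphi_2(y)}K$$
is a joint solution off the diagonal. To see this, note that between disjoint balls $G_j$ maps $L^2$ to $L^\infty$. It therefore has an $L^2$ kernel there, and interior estimates apply in each variable.

For $N\ge1$ define $\vartheta_N(t)>0$ by $t=\vartheta_N/N-1/\vartheta_N$. Given $c_0>0$ and $A\ge0$, and writing $R_B$ for the radius of $B$, put
$$u_N=A-\log\big(R_B^2-d_g(x_*,\cdot)^2\big)+\vartheta_N(\rho+c_0),\qquad r=e^{-u_N},\qquad g_N=r^{-2}g.$$
Let $d_N$ be the distance of $g_N$.

**Lemma 2.1.** *If $B$ is small, then $(B,g_N)$ is complete and has sectional curvature at most $-r^2$. On compact subsets of $B$ the following hold.*

1. *$u_N$ is bounded uniformly in $N$ on $\{\rho\le-2c_0\}$, and $u_N=N(\rho+c_0)+O(1)$ on $\{\rho\ge-c_0/2\}$.*
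2. *$|\nabla^ju_N|\lesssim\min(N^{Cj},r^{-\varepsilon j})$ for $j\ge1$ and $\varepsilon>0$, uniformly in $N$ and $A$.*
3. *$\partial_Nu_N\gtrsim N^{-C}$, and every derivative of $u_N$ in $(x,N)$ is bounded by a power of $N$.*

*Proof.* We have $\vartheta_N'=(N^{-1}+\vartheta_N^{-2})^{-1}$ and $\partial_N\vartheta_N=\vartheta_N\vartheta_N'/N^2$. Thus $\vartheta_N$ is increasing and convex, and its $t$-derivatives are bounded by polynomials in $\vartheta_N$, uniformly in $N$. Also $\vartheta_N\le1/|t|$ for $t<0$, and $\vartheta_N=Nt+O(1/t)$ for $t>0$. This gives 1–3.

The logarithmic term gives completeness and $\operatorname{Hess}u_N\ge R_B^{-2}g$. Finally, the $g_N$-curvature of a plane $\pi$ is at most $r^2(\operatorname{sec}_g\pi-\operatorname{tr}_\pi\operatorname{Hess}u_N)$. ∎

### 2.2 Recap of Standard Facts

Since $p>n$, solutions of $\mathcal L_jh=0$ lie in $W^{2,p}_{\rm loc}\subset C^1$ and satisfy the usual scale-invariant interior estimates. A solution on a connected set that vanishes on an open subset is zero [W1]. Applying this in each variable gives the same property for joint solutions.

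A smooth function $\psi$ is *pseudoconvex* if $d\psi\ne0$ and $\operatorname{Hess}\psi$ has positive trace on every two-plane containing $\nabla\psi$. If $d\chi\ne0$ on a compact set, then $e^{C\chi}$ is pseudoconvex there for large $C$. Write $\|\cdot\|$ for the $L^2$ norm and $\|v\|_{H^j_\lambda}=\sum_{|\alpha|\le j}\lambda^{-|\alpha|}\|\partial^\alpha v\|$. For pseudoconvex $\psi$, large $\lambda$ and $v$ supported in a fixed compact set, Hörmander's estimate [Hö, Ch. VIII] reads
$$\lambda^{3/2}\|v\|_{H^2_\lambda}\lesssim\|e^{\lambda\psi}\Delta e^{-\lambda\psi}v\|.\tag{2.1}$$

Now consider the product of a Cartan–Hadamard manifold with itself, and let $d(x,y)$ be the distance. Put $\sigma(\xi,\xi')=(\xi,-\xi')$ on tangent vectors, and
$$S=\Delta_x-\Delta_y,\qquad X=\sigma\nabla d\cdot\nabla,\qquad\nabla^h=\nabla_x+\nabla_y.$$
In $\nabla^h$ the second gradient is parallel transported to $x$. Let $\nabla^t$ be the gradient tangential to the level sets of $d$. Note that $Xd=0$.

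Suppose that the curvature along the geodesic from $x$ to $y$ is at most $-cr^2$, and that $rd\lesssim1$. The second variation formula gives
$$\operatorname{Hess}d\,(\sigma\nabla v,\sigma\nabla\bar v)+d^{-1}|Xv|^2\gtrsim d^{-1}|\nabla^hv|^2+r^2d\,|\nabla^tv|^2.\tag{2.2}$$
For real $\Phi$, put $A_\Phi=2\sigma\nabla\Phi\cdot\nabla+S\Phi$. Since $\sigma$ is parallel, integration by parts gives, for compactly supported $v$,
$$-2\operatorname{Re}\langle Sv,A_\Phi v\rangle=\int4\operatorname{Hess}\Phi\,(\sigma\nabla v,\sigma\nabla\bar v)-(S^2\Phi)|v|^2.\tag{2.3}$$

## 3 Carleman Estimates

Let $\lambda$ be large and $\nu=\lambda^\eta$, where $\eta>0$ is small and depends only on $n,p,p_0$. Exponents $C$ in expressions $\nu^C$ do not depend on $\eta$. We treat two situations together. In both, $G$ is a smooth metric in coordinates with $G(0)=I$, and $\Delta$ and $\nabla$ refer to $G$.

**Case I (one variable).** The weight $\psi_0$ is pseudoconvex, with $\psi_0(0)=0$ and $\nabla\psi_0=e_n+x+O(|x|^2)$. Put $r=1$, $w=x$, $D=\partial_x$, $b_2=0$ and $\mathcal L=\Delta+b_1\cdot\nabla$.

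**Case II (two variables).** There are numbers
$$\lambda^{-C_0}\le r\le\kappa\le\min(\nu r,\kappa_0),$$
with $\kappa_0$ small, such that on $\{|x|\le3+\nu^{-5}/\kappa\}$ we have $|\partial^jG|\lesssim\kappa^j$ and curvature at most $-cr^2$. Let $z=x-y$, and let $z_0$ be the positive multiple of $e_n$ with $d(0,-z_0)=1$. Put
$$w=(\kappa x,\ z-z_0),\qquad D=\partial_x+\partial_y,\qquad\psi_0=(d-1)-\nu^4(d-1)^2.$$
Let $\mathcal L$ be the pair $(\Delta_x+b_1(x)\cdot\nabla_x,\ \Delta_y+b_2(y)\cdot\nabla_y)$.

In both cases we assume $\|b_j\|_{L^p}\le\nu r^{1-n/p}$ and work in $Q=\{|w|\le\nu^{-5}\}$.

### 3.1 The Unperturbed Estimate

Let $\psi=\psi_0+h$, where $h$ is a quadratic polynomial in $w$ with $|\partial_w^2h|\lesssim\nu^{-3}$ and $|\partial_wh|\lesssim\nu^{-8}$ on $Q$. Put $\Phi=\lambda\psi$. Fix $w_1$ with $|w_1|\lesssim\nu^{-6}$, and let $Q_1=\{|w-w_1|\le\nu^2\lambda^{-1/2}\}$.

In Case I, put $T=P=e^\Phi\Delta e^{-\Phi}$, $\alpha=\beta=\nabla\psi(w_1)$ and $E=\alpha\cdot\partial_x$. In Case II, put
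$$T=e^\Phi Se^{-\Phi},\qquad P=e^\Phi(\Delta_x+\Delta_y)e^{-\Phi},\qquad(\alpha,\beta)=\sigma\nabla\psi(w_1),\qquad E=\alpha\cdot\partial_x+\beta\cdot\partial_y.$$

In Case II we have $G(x)-G(y)=O(\kappa)$ and $Dw=O(\kappa)$. Hence, in both cases,
$$T=\lambda\mathcal A_1\cdot D+r\lambda^2\mathcal A_2,\qquad P=\lambda^2\mathcal A_2',\qquad|Ew|+|Dw|\lesssim\nu^Cr.\tag{3.1}$$
Here $\mathcal A_j$ and $\mathcal A_j'$ are polynomials of degree $j$ in $\partial/\lambda$. Their coefficients, and the first two $w$-derivatives of the coefficients, are $O(\nu^C)$.

**Lemma 3.1.** *For $v\in H^2$ supported in the double of $Q_1$,*
$$r\lambda^{3/2}\|v\|+\lambda^{1/2}\|Dv\|+\lambda\|Ev\|\lesssim\nu^C\big(\|Tv\|+r\lambda^{-1/2}\|Pv\|\big).$$

*Proof.* We begin with Case II. By (2.3),
$$\|Tv\|^2\ge\|A_\Phi v\|^2+\int4\operatorname{Hess}\Phi(\sigma\nabla v,\sigma\nabla\bar v)+\big(4\operatorname{Hess}\Phi(\sigma\nabla\Phi,\sigma\nabla\Phi)-S^2\Phi\big)|v|^2.$$
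On $Q$ we have
$$\operatorname{Hess}\psi_0=(1+O(\nu^{-1}))\operatorname{Hess}d-2\nu^4\,\nabla d\otimes\nabla d.$$
The Christoffel symbols are $O(\kappa)$, and their values at $x$ and $y$ differ by $O(\kappa^2)$. Thus $D=\nabla^h+O(\kappa)\partial$, and $\kappa\le\nu r$ gives
$$|\operatorname{Hess}h(\sigma\nabla v,\sigma\nabla\bar v)|\lesssim\nu^{-1}\big(|\nabla^hv|^2+r^2|\nabla v|^2\big).$$
Moreover,
$$|Xv|\lesssim|\sigma\nabla\psi\cdot\nabla v|+\nu^{-8}\big(|\nabla^hv|+\kappa|\nabla v|\big),\qquad X\psi=Xh=O(\nu^{-8}\kappa).$$
As in (3.1), $S\psi=O(\nu^Cr)$ and $S^2\psi=O(\nu^Cr^2)$.

Apply (2.2) to $v$ and to $\psi$. The negative term $\lambda\nu^4|\sigma\nabla\psi\cdot\nabla v|^2$ is absorbed by $|A_\Phi v|^2$, and we obtain
$$\|A_\Phi v\|^2+\lambda\|\nabla^hv\|^2+\lambda r^2\|\nabla^tv\|^2\lesssim\|Tv\|^2+\nu^{-1}r^2\lambda^3\|v\|_{H^1_\lambda}^2.\tag{3.2}$$

On $Q$ the coefficients of $\lambda^{-2}P$ and $\nabla^t$ are constant up to $O(\nu^{-1})$. The frozen symbol $(\zeta+i\lambda\nabla d)^2$ does not vanish when the real covector $\zeta$ is parallel to $\nabla d$. By homogeneity and Plancherel's theorem,
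$$\lambda\|v\|_{H^2_\lambda}\lesssim\|\nabla^tv\|+\lambda^{-1}\|Pv\|.$$
This absorbs the last term of (3.2) and bounds $r\lambda^{3/2}\|v\|_{H^1_\lambda}$. The bound on $Dv$ follows. On the support of $v$,
$$|A_\Phi v-2\lambda Ev|\lesssim\nu^C\lambda^{1/2}\big(|Dv|+r|\nabla v|+r\lambda|v|\big),$$
which bounds $Ev$.

In Case I, (2.1) bounds the first two terms. The antisymmetric part of $P$, applied to $v$, has norm at most $\|Pv\|+C\lambda^{3/2}\|v\|_{H^1_\lambda}$. Freezing its coefficients bounds $Ev$. ∎

### 3.2 Good Directions

Let $\mu=\nu^{C_1}$, where $C_1$ is a large constant fixed below, and put
$$\delta=\mu\lambda^{-1/2},\qquad\ell_0=(\mu r\lambda^{1/2})^{-1},\qquad c_1=\frac{p+p_0-2n}{8p}.$$
The letter $\ell$ ranges over $\ell_0,\ell_0/2,\ell_0/4,\dots$ Let $\mathcal M_\ell b(\theta)$ be the largest average of $|b|$ over tubes of length $\ell$, radius $\delta\ell$ and direction $\theta$. Call $\theta$ *good* if
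$$\ell\,\mathcal M_\ell b_j(\theta)\le\epsilon_\ell:=\lambda^{-c_1}(\ell/\ell_0)^{c_1}\qquad\text{for all }\ell\text{ and }j=1,2.$$

Interpolating (K) with the trivial $L^\infty$ bound and rescaling, we get
$$\|\ell\mathcal M_\ell b_j\|_{L^p}\lesssim\nu\,(r\ell)^{1-n/p}\,\delta^{-(n-p_0)/p-\varepsilon}\lesssim\lambda^{-3c_1}(\ell/\ell_0)^{2c_1}.$$
By Chebyshev's inequality,
$$\big|\{\theta\in\mathbb S^{n-1}:\theta\text{ is not good}\}\big|\lesssim\lambda^{-c_1}.\tag{3.3}$$

**Lemma 3.2.** *If the directions of $\alpha$ and $\beta$ are good, then*
$$\|v\|\le\lambda^{C'}\|e^\Phi\mathcal Le^{-\Phi}v\|$$
*for all $v\in H^2$ supported in $Q_1$. The exponent $C'$ may depend on $C_0$.*

*Proof.* Put
$$f=|e^\Phi\mathcal Le^{-\Phi}v|,\qquad W=\lambda\big(|b_1(x)|+|b_2(y)|\big),\qquad V=|v|+|\nabla v|/\lambda.$$
Then $|Tv|+|Pv|\lesssim WV+f$. Sobolev embedding in each variable gives $\|WV\|\lesssim\nu\lambda^{1+n/p}\|v\|_{H^2_\lambda}$. Ellipticity of $P$ therefore yields
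$$\|v\|_{H^2_\lambda}\lesssim\|v\|+\lambda^{-2}\|f\|.\tag{3.4}$$

Choose $\varsigma\in C_c^\infty(\mathbb R^{1+n})$ equal to $1$ near $0$, and put $\varsigma_\ell=\varsigma(\ell E/i,\delta\ell D/i)$. Let $\Pi_{\ell_0}=\varsigma_{\ell_0}$ and $\Pi_\ell=\varsigma_\ell-\varsigma_{2\ell}$ for $\ell<\ell_0$, so that $\sum\Pi_\ell=\mathrm{id}$.

Each $\Pi_\ell$ is an integral of translations along $\ell tE+\delta\ell\,t'\cdot D$ against a Schwartz function of $(t,t')$. For bounded $(t,t')$, these translations move $x$ in a tube of direction $\alpha$ and $y$ in a tube of direction $\beta$. The Cauchy–Schwarz inequality therefore gives
$$\|W^{1/2}\Pi_\ell\|_{L^2\to L^2}^2\lesssim\epsilon_\ell\lambda/\ell.\tag{3.5}$$
The same bound holds for slightly enlarged multipliers, so $\|W^{1/2}\Pi_\ell v\|^2\lesssim(\epsilon_\ell\lambda/\ell)\|\Pi_\ell v\|^2$.

By (3.1), the translations change $w$ by $O(\nu^Cr\ell\,|(t,t')|)$, and $r\ell\le\mu^{-1}\lambda^{-1/2}$. For $C_1$ large, $\Pi_\ell v$ is thus $O(\lambda^{-\infty})\|v\|_{H^2_\lambda}$ outside a slight enlargement of $Q_1$. So we may apply Lemma 3.1 to it after a cutoff.

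Extend the coefficients in (3.1) to the whole space, with the same bounds. Then
$$\|[P,\Pi_\ell]v\|\lesssim\nu^Cr\ell\lambda^2\|v\|_{H^2_\lambda},$$
$$\|[T,\Pi_\ell]v\|\lesssim\nu^C\Big(\frac{\lambda r}{\delta}+r^2\ell\lambda^2\Big)\|v\|_{H^2_\lambda}\lesssim\frac{\nu^C}{\mu}\,r\lambda^{3/2}\|v\|_{H^2_\lambda}.$$
For the term $\lambda\mathcal A_1\cdot D$ we integrated by parts in $t'$, which costs $(\delta\ell)^{-1}$.

Write $v_\ell=\Pi_\ell v$. For $\ell<\ell_0$, its frequency support gives $\|v_\ell\|\lesssim\ell\|Ev_\ell\|+\delta\ell\|Dv_\ell\|$. For $\ell=\ell_0$, note that $\lambda/\ell_0=\mu r\lambda^{3/2}$. So in both cases $(\lambda/\ell)\|v_\ell\|$ is at most $C\mu$ times the left side of Lemma 3.1 for $v_\ell$.

We also have
$$\|v_\ell\|_{H^1_\lambda}\lesssim\|v_\ell\|+\min(\lambda^{-2},\ell/\lambda)\|Pv_\ell\|.$$
This follows from ellipticity and, when $\ell<1/\lambda$, from the fact that the frequencies of $v_\ell$ are $\gtrsim1/\ell$. Combining these estimates,
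$$\frac\lambda\ell\|v_\ell\|_{H^1_\lambda}\lesssim\nu^C\mu\big(\|\Pi_\ell Tv\|+\|\Pi_\ell Pv\|\big)+\frac{\nu^C}\mu\,\frac\lambda{\ell_0}\|v\|_{H^2_\lambda}.\tag{3.6}$$
Here $C$ does not depend on $C_1$, and we fix $C_1>C$.

Let $Y=\|W^{1/2}V\|$ and $Z=(\lambda/\ell_0)^{1/2}\|v\|_{H^2_\lambda}$. The adjoint of (3.5) gives
$$\|\Pi_\ell Tv\|+\|\Pi_\ell Pv\|\lesssim(\epsilon_\ell\lambda/\ell)^{1/2}Y+\|f\|.$$
Insert this into (3.6) and sum over $\ell$, using (3.4) for $Z$ and (3.5) for $Y$. The result is
$$Y+Z\lesssim\big(\nu^C\mu\lambda^{-c_1/2}+\nu^C/\mu\big)(Y+Z)+\lambda^{C'}\|f\|.$$
For small $\eta$ and large $\lambda$ the first term is absorbed. ∎

### 3.3 Choice of Direction

**Proposition 3.3.** *Let $v\in H^2(Q)$, and let $F(w)$ be the $L^2$ norm of $v$ on the Riemannian ball about $w$ of a fixed radius comparable to $1/\lambda$. Suppose that $F(0)>0$ and*
$$Fe^{\lambda\psi_0}\lesssim F(0)\,e^{\lambda\nu^{-3}|w|^2}\quad\text{on }\tfrac12Q.$$
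*Then $\|e^{\lambda\psi_0}\mathcal Lv\|_{L^2(Q)}\ge e^{-\lambda/\nu}F(0)$ for large $\lambda$.*

*Proof.* For $|a|\le\nu^{-9}$ put $\psi^a=\psi_0-2\nu^{-3}|w|^2+a\cdot w$. Choose a point $w_a$ maximizing $Fe^{\lambda\psi^a}$ on $\frac12Q$. The maximum $F_a$ is at least $F(0)$, so the hypothesis gives $|w_a|\lesssim\nu^{-6}$.

Comparing the maxima for two parameters gives $(w_a-w_{\tilde a})\cdot(a-\tilde a)\ge0$. Hence
$$|(w_a+a)-(w_{\tilde a}+\tilde a)|^2\ge|w_a-w_{\tilde a}|^2+|a-\tilde a|^2.\tag{3.7}$$

Let $w'$ denote the first $n-1$ coordinates of $x$ in Case I, and of $z$ in Case II. Let $a'$ denote the corresponding coordinates of $a$. The vector $\alpha=\nabla_x\psi^a(w)$ satisfies
$$\alpha'/\alpha_n=w'+a'+R(w,a),\qquad\operatorname{Lip}R\le\tfrac14.\tag{3.8}$$
In Case I this follows from the normalization of $\nabla\psi_0$. In Case II it holds because $\nabla_xd$ is a positive multiple of $z+O(\kappa)$, where the error is $O(\kappa)$ in $C^1$ as a function of $w$. The same formula holds for $\beta=-\nabla_y\psi^a(w)$.

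In the vector $w_a+a$, replace the components $w_a'+a'$ by $\alpha'/\alpha_n$. By (3.7) and (3.8), the resulting map of $a$ is injective, has a Lipschitz inverse, and has bounded range. By (3.3), the parameters $a$ for which $\alpha$ is not good have outer measure $O(\lambda^{-c_1})$. The same is true for $\beta$.

The ball of parameters has measure $\gtrsim\nu^{-18n}$. For small $\eta$ we can therefore fix $a$ such that both directions are good. Put
$$w_1=w_a,\qquad\psi=\psi^a-\nu^{-3}|w-w_a|^2.$$
The added term does not change the gradient at $w_1$.

Apply Lemma 3.2 to $\chi e^\Phi v$, where $\chi$ is supported in $Q_1$ and equals $1$ on the concentric half ball. On the support of $\nabla\chi$ we have $Fe^\Phi\le e^{-\nu/4}F_a$. Interior estimates on balls of radius comparable to $1/\lambda$ give
$$F_a\le\lambda^{C'}\big(e^{-\nu/4}F_a+\|e^\Phi\mathcal Lv\|_{L^2(Q)}\big).$$
The first term is absorbed, and $|\Phi-\lambda\psi_0|\lesssim\lambda\nu^{-13}$ on $Q$. ∎

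**Corollary 3.4.** *Let $\psi$ be pseudoconvex near a compact set, for any smooth metric, and let $b\in L^p$. For $v\in H^2$ supported in that set,*
$$\|e^{t\psi}v\|_{H^2}\le e^{o(t)}\|e^{t\psi}(\Delta+b\cdot\nabla)v\|\qquad\text{as }t\to\infty,$$
*uniformly in $v$.*

*Proof.* Let $x_0$ maximize $e^{t\psi(x)}\|v\|_{L^2(B(x,1/t))}$. Put $\lambda=t|\nabla\psi(x_0)|$ and $\psi_0=(\psi-\psi(x_0))/|\nabla\psi(x_0)|$. A linear change of coordinates gives $G(0)=I$ and $\nabla\psi_0(0)=e_n$.

A further change $x\mapsto x+\mathsf B(x,x)$, with $\mathsf B$ symmetric bilinear, adds the arbitrary matrix $2\mathsf B(\cdot,e_n)$ to the derivative of $\nabla\psi_0$ at $0$. So we are in Case I, uniformly in $x_0$. Proposition 3.3 bounds $\|e^{t\psi}v\|$, and (3.4) gives the $H^2$ bound. ∎

## 4 Mixed Green's Function

### 4.1 Continuation

The following consequence of Corollary 3.4 is proved in Appendix A.

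**Lemma 4.1.** *Let $N_j\Subset D_j\Subset B$ be open. Let $\psi_j$ be pseudoconvex near $\overline{D_j}$ for a metric conformal to $g$, and put $\psi=\psi_1(x)+\psi_2(y)$. Let $Z\subset D_1\times D_2$ be relatively closed, and suppose that $Z\cap\{\psi\ge-2\delta\}$ is a compact subset of $N_1\times N_2$ for some $\delta>0$.*

*Then for every joint solution off $Z$ there is a joint solution on $\{\psi>-\delta\}$ that agrees with it outside $N_1\times N_2$.*

**Proposition 4.2.** *The kernel $k$ extends as a joint solution to $(B_0\times B_0)\setminus\mathrm{diag}$, for some ball $B_0$ about $x_*$.*

*Proof.* *Step 1: separated points.* Use coordinates $(x',\rho)$ centred at $x_*$. Fix $a>0$ small, and then $t_0\ll a$ such that $\Sigma\cap\{\rho\ge-2t_0\}\subset\{|x'|<a/2\}$. Put
$$D_2=\{|y'|<a,\ |\rho+t_0|<t_0/2\},\qquad N_2=\{|y'|<a/2,\ |\rho+t_0|<t_0/3\}.$$
Let $N_1\Subset D_1$ be balls about $x_*$ disjoint from $D_2$.

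Choose $C$ so that $\chi=y_1+a+1-C(\rho+t_0)^2$ is below $-1$ when $|\rho+t_0|\ge t_0/4$. Since $\partial_{y_1}\chi=1$, the function $\psi_2=e^{C'\chi}-1$ is pseudoconvex for large $C'$. With $\psi_1=C''\rho$ and $C''$ large, Lemma 4.1 applies to $Z=\Sigma\times\Sigma$ and $\delta=1/4$.

We obtain a joint solution on $V\times W$, where $V$ is a small ball about $x_*$ and
$$W=\{|y'|<a,\ |\rho+t_0|<t_1\}$$
for a small $t_1$. It equals $k$ when $|y'|>a/2$. Unique continuation in $y$ shows that it equals $k$ when $x\in U$. Unique continuation in $x$ then shows the same when $y\in U$. We extend $k$ to $W\times V$ in the same way.

*Step 2: shrinking tubes.* Let $B'=\{|x'|<a,\ -t_0<\rho<a\}$. Let $O_0$ be the part of $B'\times B'$ where $k$ is now defined, and let $Z_0$ be its complement. Choose $c_0\ll t_0$ such that the cap $\Sigma_0=\Sigma\cap\{\rho\ge-2c_0\}$ lies in $V$.

By Lemma 2.1 there is $R$ with $d_1<R$ on $B'\times B'$ and $d_N<R$ on $(B'\cap\{\rho\le-2c_0\})^2$ for all $N$. A point of $Z_0\cap\{d_N\ge R\}$ therefore has one coordinate in $\Sigma_0$. By Step 1, its other coordinate lies in $\Sigma\cap\{\rho\ge-t_0+t_1\}$, which is compact in $B'$.

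We claim that $k$ extends to each of the increasing sets $O_0\cup\{d_N>R\}$. This holds for $N=1$ and passes to increasing limits. By compactness, it suffices to continue $k$ across each point $(x_0,y_0)\in Z_0\cap\{d_N=R\}$.

Use $g_N$-normal coordinates $\xi_1,\xi_2$ about $x_0,y_0$, split along and across the joining geodesic. By the second variation formula,
$$d_N-R\ge l_1(\xi_1)+l_2(\xi_2)+4c\big(|\xi_1^\perp|^2+|\xi_2^\perp|^2\big)-O(|\xi|^3),$$
where $l_1+l_2$ is the differential of $d_N$ and $c>0$. The functions
$$\psi_j=l_j+2c|\xi_j^\perp|^2-c|\xi_j^\parallel|^2$$
are pseudoconvex near $0$, and $\psi_1+\psi_2\le-c|\xi|^2/2$ on $\{d_N\le R\}$. Lemma 4.1 gives a joint solution near $(x_0,y_0)$.

This solution agrees with $k$ on $\{d_N>R\}$. Indeed, moving $x$ along $\nabla l_1$ increases both $d_N$ and $\psi_1$ and leads out of $N_1$, so unique continuation applies.

It also agrees with $k$ at nearby points of $O_0$. From a point of $U\times B'$ or $W\times V$ we reach $\{d_N>R\}$ within $O_0$ by moving $y$. From a point of $B'\times U$ or $V\times W$ we move $x$. For the sets involving $V$ we use $\Sigma_0\subset V$. The local extensions glue on a thin collar of the hypersurface, and the claim follows.

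Finally, $d_N(x,y)\to\infty$ for distinct $x,y\in\{\rho>-c_0/2\}$. ∎

### 4.2 The Transfer Operator

Shrink $B_0$ so that $k$ is defined off the diagonal near $\overline{B_0}\times\overline{B_0}$, and so that the Dirichlet problem for $\mathcal L_2$ in $B_0$ is uniquely solvable. If $\mathcal L_2h=0$ near $x$, define
$$\mathcal Th(x)=-\int k(x,y)\,\mathcal L_2(\chi h)(y)\,e^{2\varphi_2(y)}\,dV_g(y),$$
where $\chi$ is a cutoff equal to $1$ near $x$ and supported where $h$ is a solution.

Since $\mathcal L_2$ is symmetric for $e^{2\varphi_2}dV_g$, this does not depend on $\chi$. Also $\mathcal L_1\mathcal Th=0$, and $\mathcal Th=e^{\varphi_2-\varphi_1}h$ in $U$.

Let $m(x,s)$ be the $L^2$ norm of $k(x,\cdot)$ on $\{s\le d_g(x,\cdot)\le2s\}$. Cutting off $h-h(x)$ on this annulus gives
$$|\mathcal Th(x)-h(x)\mathcal T1(x)|\lesssim s^{n/2-1}m(x,s)\|h\|_{C^1}.\tag{4.1}$$

**Lemma 4.3.** *For $x\in\frac12B_0$, $\varepsilon>0$ and $0<s'\ll s\ll1$,*
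$$m(x,s)\lesssim s^{-\varepsilon}\big((s'/s)^{n/2-1}m(x,s')+s^{2-n/2}\big).$$
*If $x\in U$, the first term may be omitted, and so $|k(x,y)|\lesssim d_g(x,y)^{2-n-\varepsilon}$.*

*Proof.* Let $|f|\le1$ be supported in $\{s/2\le d_g(x,\cdot)\le4s\}$. Solve $\mathcal L_2h=f$ in $B_0$ with zero boundary values. The $W^{2,p_1}$ estimates with $p_1$ just above $n$, and just above $n/2$, give
$$\|h\|_{C^1}\lesssim s^{1-\varepsilon},\qquad\|h\|_{L^\infty}\lesssim s^{2-\varepsilon}.$$

Let $\chi_1\in C_c^\infty(B_0)$ equal $1$ on $\frac34B_0$. Green's formula gives
$$\int kf\,e^{2\varphi_2}=-\mathcal Th(x)-\int k\,[\mathcal L_2,\chi_1]h\;e^{2\varphi_2}.$$
The last integral is $O(\|h\|_{L^\infty})$. Bound $\mathcal Th(x)$ by (4.1) at radius $s'$, or by $C|h(x)|$ if $x\in U$. This bounds the $L^1$ norm of $k(x,\cdot)$ on the larger annulus. Interior estimates pass to $m(x,s)$ at the cost of a factor $s^{-n/2}$. ∎

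### 4.3 Proof of Theorem 1.4

Let $O=\frac14B_0$. Choose $c_0$ with $\Sigma\cap\{\rho\ge-2c_0\}\subset O$, and take $A$ large. Fix $\varepsilon>0$, and for $N_1>2$ put
$$\Theta(N)=e^{\varepsilon N}+(N_1-N)^{-1/\eta^2}.$$
Let $N(x,y)$ be defined by $d_N(x,y)=1$. The function $\log|k|-\Theta(N(x,y))$ attains its maximum over the pairs with $x\in\overline O$ and $1\le N(x,y)<N_1$.

We claim that this maximum is bounded above independently of $N_1$. The theorem then follows by letting $N_1\to\infty$, since $N(x,y)\lesssim\log(1/d_g(x,y))$ for $x$ near $x_*$.

Suppose the claim fails. Then we find maximum points $(x_0,y_0)$ at which $N_*=N(x_0,y_0)$ and the maximum are arbitrarily large. A neighbourhood of $\partial O$ lies in $U\cup\{\rho<-2c_0\}$, and there $\log|k|\lesssim N$ by Lemmas 2.1 and 4.3. So $x_0$ stays away from $\partial O$.

Put $r=e^{-u_{N_*}(x_0)}$ and $\kappa=\min(r^{1/2},N_*^Cr)$. Dilate coordinates at $x_0$ by $1/r$, and normalize them linearly so that $G=g_{N_*}$ satisfies $G(0)=I$ and $x_0-y_0$ points along $e_n$. Let
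$$\upsilon=\partial_N\log d_N(x_0,y_0)\big|_{N=N_*},\qquad\lambda=\Theta'(N_*)/\upsilon.$$
By Lemma 2.1, $N_*^{-C}\lesssim\upsilon\lesssim N_*^C$, so $\lambda\ge e^{\varepsilon N_*/2}$. Hence every fixed power of $N_*$ is $O(\nu^{1/10})$, and so are $(N_1-N_*)^{-1}$ and $\Theta''/\Theta'$. Also $r\ge\lambda^{-C_0}$ for some $C_0=C_0(\varepsilon)$.

With respect to $G$, the drifts are comparable in size to $r\,|b_j-(n-2)\nabla u_{N_*}|$. Their $L^p$ norms in the dilated coordinates are at most $\nu r^{1-n/p}$. So we are in Case II.

Write $d=d_{N_*}$. The derivatives of $\log d_N$ in $(w,N)$ are bounded by powers of $N_*$. Taylor expansion on $Q$ therefore gives
$$\Theta(N(x,y))-\Theta(N_*)=-\lambda(d-1)\big(1+O(\nu^{1/2}|w|)\big)\le-\lambda\psi_0+\lambda\nu^{-3}|w|^2.$$
For the last step we used Young's inequality; the implied constant is small for large $\lambda$.

By maximality, $|k|e^{\lambda\psi_0}\le|k(x_0,y_0)|e^{\lambda\nu^{-3}|w|^2}$ on $Q$. Interior estimates give $F(0)\gtrsim\lambda^{-n}|k(x_0,y_0)|>0$, so $k$ satisfies the hypothesis of Proposition 3.3. Its conclusion contradicts $\mathcal Lk=0$. ∎

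## 5 Small Frequencies

Theorem 1.4 lets us cut off the kernel near $\{d_N=1\}$ with a negligible error, provided the weight vanishes rapidly there. After that cutoff, derivatives cost only small powers of $r$. We compensate for these by averaging along the diagonal.

### 5.1 A Weighted Estimate

Take $B_1\subset\frac14B_0$, with the bound of Theorem 1.4 valid near its closure. Fix a small $\varepsilon>0$, depending on $n$ and $p$, and take $A$ large. Write
$$r=r(x),\qquad d=d_N(x,y),\qquad s=d_g(x,y),\qquad t=\min(1,d-1).$$
We work where $s\le4r^{1/4}$. There $r(y)\approx r(x)$ and $s\approx rd$.

In a fixed chart let $D=\partial_x+\partial_y$, and put
$$\mathcal S=\Delta_x-\frac{r(y)^2}{r(x)^2}\Delta_y,\qquad\|H\|_j=\big\|r^{-1}t^je^{-1/(d-1)}H\big\|_{L^2}.$$
Operators and measures now refer to $g$. With $\mathsf M$ the Hardy–Littlewood maximal operator, let
$$\mathfrak b_j=1+\mathsf M(|b_j|^2)^{1/2}\in L^p,\qquad\mathfrak b=\mathfrak b_1(x)+\mathfrak b_2(y).$$
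Constants in this subsection are independent of $N$ and $A$. The first lemma is proved in Appendix B.

**Lemma 5.1.** *Let $j\in\{0,2\}$, and let $H\in H^2$ be supported in $\{x\in\frac12B_0,\ t\ge r^\varepsilon/2,\ s\le4r^{1/4}\}$. Then*
$$\|\mathfrak bH\|_j\lesssim\|s\mathcal SH\|_j,\qquad\|r^\varepsilon DH\|_j\lesssim\|s\mathcal SH\|_j+\|s\nabla H\|_j.$$

**Proposition 5.2.** *Let $H\in H^2$ be supported in $\{x\in B_1,\ t\ge r^\varepsilon,\ s\le2r^{1/4}\}$, and put $f=|\mathcal L_1H|+|\mathcal L_2H|$. Then $\|H\|_0\lesssim\|sf\|_0$.*

*Proof.* Put
$$Y=\|\mathfrak bH\|_0+\|sf\|_0,\qquad J=|b_1||\nabla_xH|+|b_2||\nabla_yH|.$$

*Step 1: an estimate with loss.* On a small ball $B''\subset B$ of radius $\ell$, split a function $h$ into a solution of the homogeneous equation and a Dirichlet solution with source $\mathcal L_jh$. The gradient estimate for the first part and Sobolev's inequality for the second give
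$$\int_{B''}|b_j|^2|\nabla h|^2\lesssim\ell^{-2}\int_{2B''}\mathfrak b_j^2|h|^2+\int_{2B''}|\mathcal L_jh|^2.$$

Our weights are essentially constant on balls of radius $\ell=ct^2s$. Summing over such balls gives $\|sJ\|_2\lesssim Y$, and hence $\|s\Delta_xH\|_2+\|s\Delta_yH\|_2\lesssim Y$. Interior estimates and Lemma 5.1 now give
$$\|s\nabla H\|_2+\|s^2\nabla^2H\|_4+\|r^\varepsilon DH\|_2\lesssim Y.$$
The energy estimate for $DH$, whose Laplacian is $D(\Delta_x+\Delta_y)H$ plus a second order operator applied to $H$, gives $\|r^\varepsilon s\nabla DH\|_4\lesssim Y$. Since $t\ge r^\varepsilon$,
$$\|r^{5\varepsilon}\mathcal N\|_0+\|r^{2\varepsilon}sJ\|_0\lesssim Y,\qquad\mathcal N:=|DH|+s|\nabla H|+s|\nabla DH|+s^2|\nabla^2H|.\tag{5.1}$$

*Step 2: averaging.* Let $\varrho=r^{1/8}$. For $|a|\le1$, a subscript $a$ denotes composition with $x\mapsto x+\varrho(x)a$ in each variable. A bar denotes the average over $a$ against a fixed smooth probability density.

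These maps are the identity up to $O(\varrho r^{-C\varepsilon})$ in $C^3$. They change $r$, $s$ and $d$ by relative amounts of the same size, so they preserve our weights up to constants.

For any $F$ supported like $H$, the weighted $L^2$ norms of $\varrho^{-1}(F_a-F_{\tilde a})$ and $D(F_a-F_{\tilde a})$ are bounded by that of $r^{-C\varepsilon}(|DF|+s|\nabla F|)$. Let $\mathfrak c\in L^p$ be a function of $x$ or of $y$. On a ball of radius $\varrho$ its $L^n$ norm is $O(\varrho^{1-n/p})$. Sobolev's inequality on such balls, with $x-y$ fixed, gives
$$\|\mathfrak c\,(H_a-H_{\tilde a})\|_0+\big\|\mathfrak c\,s\big((\partial H)_a-(\partial H)_{\tilde a}\big)\big\|_0\lesssim\|\varrho^{1-n/p}r^{-C\varepsilon}\mathcal N\|_0.\tag{5.2}$$

The same map acts on $x$ and on $y$, so the second order errors in the two Laplacians nearly cancel. Using $\partial_x^2-\partial_y^2=(\partial_x-\partial_y)D$, we find
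$$s\,|\mathcal SH_a-(\mathcal SH)_a|\lesssim\varrho r^{-C\varepsilon}\mathcal N_a.$$

Now put $H^\flat=e^{\bar\varphi_1(x)+\bar\varphi_2(y)}\bar H$. Because $b_j=2\nabla\varphi_j$, this conjugation removes the averaged drift. What remains of the drift terms is
$$\overline{\nabla\varphi_{j,a}\cdot\nabla H_a}-\nabla\bar\varphi_j\cdot\nabla\bar H=\overline{\nabla\varphi_{j,a}\cdot\nabla(H_a-\bar H)},$$
which (5.2) controls, up to $\varrho r^{-C\varepsilon}J$. The conjugation also creates a potential of size $|\nabla^2\bar\varphi_j|+|\nabla\bar\varphi_j|^2\lesssim\mathfrak b_j/\varrho$. Therefore
$$\|s\mathcal SH^\flat\|_0\lesssim\|sf\|_0+\big\|\varrho^{1-n/p}r^{-C\varepsilon}(\mathcal N+sJ)\big\|_0+\|(s/\varrho)\,\mathfrak b\bar H\|_0.$$

Apply Lemma 5.1 to $H^\flat$. The last term is absorbed because $s/\varrho\lesssim r^{1/8}$. Estimating $H-\bar H$ by (5.2), and using (5.1), we obtain
$$\|\mathfrak bH\|_0\lesssim\|sf\|_0+\big(\sup r^{(1-n/p)/8-C\varepsilon}\big)\,Y.$$
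For small $\varepsilon$ and large $A$ the supremum is small. Since $\mathfrak b\ge1$, the proposition follows. ∎

### 5.2 Proof of Proposition 1.3

Choose $c_0$ such that $\Sigma\cap\{\rho\ge-2c_0\}\subset B_1$. Take $\chi\in C_c^\infty(B_1\cap\{\rho<\varepsilon c_0\})$ equal to $1$ near this cap. A neighbourhood $\mathcal V$ of $\operatorname{supp}\nabla\chi$ then lies in $U\cup\{\rho<-2c_0\}$. Fix $A$ so large that $r^{1/4}$ is much smaller than the width of $\mathcal V$.

Put $\tau=e^{Nc_0(1+2\varepsilon)}$. Then $1/r\lesssim\tau$ near $\operatorname{supp}\chi$, and $1/r\gtrsim\tau^{1-3\varepsilon}$ on a small ball $B_2\subset\{\chi=1\}$ about $x_*$. By Lemmas 2.1 and 4.3,
$$m(x,s)\lesssim s^{2-n/2-\varepsilon}\qquad\text{for }x\in\mathcal V,\ s\gtrsim r(x).\tag{5.3}$$

Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Apply Proposition 5.2 to
$$H=\chi(x)\,\zeta(s/r^{1/4})\,\big(1-\zeta((d-1)/r^\varepsilon)\big)\,k.$$
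This gives
$$I:=\int_{\{\chi=1\}}r^{-2}m(x,3r)^2\,dx\lesssim\|sf\|_0^2.$$
The error $f$ comes from the three cutoffs. In each case interior estimates reduce it to norms of $k$ itself.

* **Inner cutoff.** The weight is at most $r^{-1}\exp(-r^{-\varepsilon}/2)$, while $|k|\lesssim\exp(Cr^{-\varepsilon/2})$ by Theorem 1.4. The contribution is $O(1)$.
* **The cutoff $\chi$.** The contribution is at most $C\int_{\mathcal V}r^{-2}\sum_sm(x,s)^2$, summed over dyadic $s\gtrsim r$. By (5.3) this is $O(\tau^{2+C\varepsilon}(1+\tau^{n-4}))$.
* **Outer cutoff.** The contribution is at most $C\int r^{-2}s^{-2}m(x,s)^2$, for boundedly many $s\approx r^{1/4}$. By Lemma 4.3 on $\{\chi=1\}$ and (5.3) on $\mathcal V$, this is at most
$$C\big(\sup r^{3n/4-2-\varepsilon}\big)I+O\big(\tau^{2+(n-2)/4+C\varepsilon}\big),$$
where the first constant does not depend on $A$.

Since $n\ge3$, the multiple of $I$ is absorbed, and $I\lesssim\tau^{n-3/4+C\varepsilon}$. Consequently
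$$\int_{B_2}r^{n-2}m(x,3r)^2\,dx\lesssim\tau^{-3/4+C\varepsilon}\longrightarrow0\qquad\text{as }N\to\infty.$$

By (4.1), $\mathcal Th=ch$ for every local solution of $\mathcal L_2h=0$ in $B_2$, where $c=\mathcal T1$. Since $\mathcal L_1c=0$,
$$0=\mathcal L_1(ch)=2\big(\nabla c+c\nabla(\varphi_1-\varphi_2)\big)\cdot\nabla h.$$
On a small ball, the solutions with coordinate functions as boundary values are $C^1$-close to those functions, so their gradients span. Thus $ce^{\varphi_1-\varphi_2}$ is constant on $B_2$. It equals $1$ on $U$.

Hence $e^{\varphi_2}=ce^{\varphi_1}$ is annihilated by both $L_1$ and $L_2$. As it does not vanish, $q_1=q_2$ in $B_2$. ∎

## 6 Uniqueness of Coefficients

*Proof of Theorem 1.1.* Embed $M$ in a closed manifold of the same dimension. Let $\Omega$ be the union of $M^\circ$ and a two-sided collar over $\Gamma$. Extend the coefficients $F_j$ and $q_j^0$ by zero, and fix a ball $B_e\subset\Omega\setminus M$.

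The operators $L_j\colon H^1_0(\Omega)\to H^{-1}(\Omega)$ are symmetric and Fredholm of index zero. If $v\ne0$ lies in the kernel of one of them, unique continuation gives $V\in C_c^\infty(B_e)$ with $\int Vv^2\ne0$. Adding a small nonzero multiple of $V$ to both operators lowers the dimension of that kernel and does not raise the dimension of the other. After finitely many steps both operators are invertible.

Let $f\in C_c^\infty(B_e)$. The restriction of $G_1f$ to $M$ is a solution in $H^1_\Gamma$. Replace it by the solution for $q_2$ with the same Cauchy data. The resulting function lies in $H^1_0(\Omega)$ and solves $L_2v=f$. So $G_1f=G_2f$ in $B_e$.

Let $U$ be the component containing $B_e$ of the largest open set where $q_1=q_2$. Unique continuation gives $G_1=G_2$ on $U\times B_e$. Symmetry and a second application give $G_1=G_2$ on $U\times U$.

If $U\ne\Omega$, some small geodesic ball in $U$ has a boundary point in $\Omega\setminus U$. This contradicts Proposition 1.3. Hence $q_1=q_2$ in $\Omega$, which is the assertion. ∎

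*Proof of Corollary 1.2.* We first show that $\gamma_1=\gamma_2$ on $\Gamma$. Take boundary values of unit $H^{1/2}$ norm whose supports shrink to $x_0\in\Gamma$. The corresponding solutions tend weakly to zero, so by Caccioppoli's inequality their energy concentrates at $x_0$. Using the solution for each conductivity as a competitor for the other shows that the ratio of the two energies tends to $\gamma_1(x_0)/\gamma_2(x_0)$. This ratio is $1$ by hypothesis.

Let $F_j=-\nabla\log\sqrt{\gamma_j}$ and $q_j^0=|F_j|^2$. Then
$$\mathfrak a_{q_j}(v,h)=\int_M\gamma_j\,\nabla\big(v/\sqrt{\gamma_j}\big)\cdot\nabla\big(h/\sqrt{\gamma_j}\big),$$
so $C_{q_1}^\Gamma=C_{q_2}^\Gamma$. Also $\mathfrak a_{q_j}(\sqrt{\gamma_j},\cdot)=0$.

By Theorem 1.1, the function $\sqrt{\gamma_1}-\sqrt{\gamma_2}$ solves $L_1v=0$ with zero Cauchy data on $\Gamma$. Its extension by zero is a solution in $\Omega$, and it vanishes by unique continuation. ∎

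## Appendix

### A Extension of Joint Solutions

*Proof of Lemma 4.1.* A conformal change of metric alters $\mathcal L_j$ only by a smooth factor and a smooth drift. Corollary 3.4 and orthogonal projection onto the range therefore give linear left inverses
$$J^j_t\colon L^2(D_j)\to H^2_0(D_j)$$
of $\mathcal L_j$. Their norms in the spaces weighted by $e^{t\psi_j}$ are $e^{o(t)}$. We let $J_t^j$ act in the $j$-th variable on Hilbert tensor products.

Let $k$ be the given joint solution. Choose $\chi$ vanishing near $Z\cap\{\psi\ge-2\delta\}$, with $1-\chi\in C_c^\infty(N_1\times N_2)$. Choose $\zeta$ equal to $1$ on $\{\psi\ge-\delta\}$ and to $0$ on $\{\psi\le-3\delta/2\}$. Put
$$f_j=\zeta\,\mathcal L_j(\chi k),\qquad e=\mathcal L_2f_1-\mathcal L_1f_2.$$
The $f_j$ are supported in $N_1\times N_2$. Since $\mathcal L_1$ and $\mathcal L_2$ commute, $e\in L^2$ is supported in $\{\psi\le-\delta\}$.

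From $f_1=J^2_t(e+\mathcal L_1f_2)$ we obtain
$$J^1_{t'}f_1=J^2_tf_2+J^1_{t'}J^2_te\qquad\text{for }t'=t,\ t+1.$$
With the weight $e^{t\psi}$, each of $J_t^1e$, $J_t^2e$ and $J^1_{t'}J^2_te$ has norm at most $e^{-\delta t+o(t)}$. Hence $v_t=J^1_tf_1$ converges locally in $H^2\otimes H^2$ on $\{\psi>-\delta\}$, as $t\to\infty$ through the integers. Its limit $v$ is also the limit of $J_t^2f_2$.

We have
$$\mathcal L_2J^1_tf_1=f_2+J_t^1e,\qquad\mathcal L_1J^2_tf_2=f_1-J^2_te,$$
so $\chi k-v$ is a joint solution on $\{\psi>-\delta\}$. The two expressions for $v$ show that it vanishes when $y\notin N_2$ and when $x\notin N_1$. ∎

### B The Multiplier Estimate

*Proof of Lemma 5.1.* We work in the metric $g_N$. Put
$$\kappa=r^{1-\varepsilon},\qquad\omega=t^je^{-1/(d-1)},\qquad v=(r(x)r(y))^{(n-2)/2}H.$$
By conformal covariance,
$$\|H\|_j\approx\|\omega rv\|,\qquad\|s\mathcal SH\|_j\approx\big\|\omega d\,(Sv+O(\kappa^2)v)\big\|.$$

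On the support of $v$ we have $d\lesssim r^{-3/4}$, and the $i$-th derivatives of the curvature are $O(\kappa^{2+i})$. Expansion in normal coordinates gives
$$\Delta_xd=\frac{n-1}d-\frac d3\operatorname{Ric}_x(\nabla_xd,\nabla_xd)+O(\kappa^3d^2),$$
and each derivative of the remainder costs $1/d$. The Ricci terms at $x$ and $y$ cancel to the same order. Thus $Sd=O(\kappa^3d^2)$, with the same rule for derivatives.

Apply (2.3) with $\Phi=\Psi(d)$, where
$$\Psi'=(d-1)^{2j}d^{1-2j}e^{-2/(d-1)}\approx d\,\omega^2,\qquad\Psi'/d\le\Psi''\lesssim t^{-2}\omega^2.$$
Since $Xd=0$, we have $S\Phi=\Psi'Sd$ and $S^2\Phi=O(t^{-2}\omega^2\kappa^3d)$. The latter is $o(1)\,\omega^2r^2$ as $A\to\infty$. By (2.2) and the Cauchy–Schwarz inequality,
$$\|\omega\nabla^hv\|+\|\omega rd\,\nabla^tv\|\lesssim\|s\mathcal SH\|_j+o(1)\|\omega rv\|.\tag{B.1}$$

Define
$$F(x)^2=\int_{T_xB}|v(x,\exp_x\xi)|^2\,\omega(|\xi|)^2\,d\xi.$$
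Differentiating in $x$ with $\xi$ parallel produces $\nabla^hv+O(\kappa^2d^2)\nabla^tv$, by the Jacobi equation. Since $\kappa^2d\le r$, the norm $\|\nabla F\|$ is bounded by the left side of (B.1).

With $u=u_N$, convexity gives
$$\operatorname{div}_g\big(e^{(n-2)u}\nabla_gu\big)\gtrsim e^{(n-2)u}\big(1+|du|_g^2\big).$$
Integrating against $F^2$ yields the Hardy inequality $\|r(1+|du|_g)F\|\lesssim\|\nabla F\|$. This absorbs the last term of (B.1).

Sobolev's inequality for $g$, applied to $r^{-(n-2)/2}F$, then gives $\|F\|_{L^{2n/(n-2)}(g_N)}\lesssim\|\nabla F\|$. Since $\|r\mathfrak b_1\|_{L^n(g_N)}=\|\mathfrak b_1\|_{L^n(g)}$, Hölder's inequality bounds $\|\mathfrak b_1H\|_j$. Exchanging $x$ and $y$ bounds $\|\mathfrak b_2H\|_j$.

The second assertion follows from $r|Dv|\lesssim|\nabla^hv|+\kappa d\,|\nabla v|$ and $|du|_g\lesssim r^{-\varepsilon}$. ∎
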